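# The Willmore problem for non-orientable surfaces in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed non-orientable surface we determine the infimum of the Willmore energy of its immersions in $\mathbb R^3$, and whether it is attained. In even genus the infimum is $8\pi$ and is never attained. This disproves Kusner's 1989 conjecture that Lawson's Klein bottle minimizes among all Klein bottles. In odd genus the infimum is $12\pi$ and is always attained, by inversions of complete minimal surfaces with three planar ends.

## 1. Introduction

Let $W(f)=\int H^2\,dA$, normalized so that a round sphere has energy $4\pi$. Let $N_n$ be the connected sum of $n$ projective planes, and put
$$W_n=\inf\{W(f): f:N_n\to\mathbb R^3\text{ is a smooth immersion}\}.$$
Marques and Neves [MN, §4] asked for this infimum and whether it is attained.

**Previous results.** Minimizers exist for all orientable surfaces, by Simon [Si] and Bauer–Kuwert [BK]. In $\mathbb R^4$ they exist for the Klein bottle [BHM]. They exist there for all non-orientable surfaces by recent work of Karpukhin–Kusner–McGrath–Stern [KKMS] and work of West cited in that paper. For non-orientable surfaces in $\mathbb R^3$, the following was known.

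* The Li–Yau inequality [LY] gives $W_n\ge8\pi$. Combined with Banchoff's theorem [Ba], it gives $W_n\ge12\pi$ for odd $n$.
* Bryant [Br] and Kusner [K1] proved that $W_1=12\pi$ is attained.
* Kusner [K2] gave upper bounds in every regular homotopy class. He conjectured that $W_2$ is attained by Lawson's Klein bottle $\tau_{1,2}$, whose energy is about $9.7\pi$. See [BHM, §1] and Bernstein–Ketover [BeK, Conjecture 5], where the conjecture is studied under a symmetry assumption.
* No Klein bottle in $\mathbb R^3$ has energy exactly $8\pi$ [BHM, §1].

To my knowledge, neither the value of $W_n$ nor its attainment was known for any $n\ge2$.

**Theorem A.**

1. *If $n$ is even, then $W_n=8\pi$ and the infimum is not attained.*
2. *If $n$ is odd, then $W_n=12\pi$ and the infimum is attained. For odd $n\geq3$ there are minimizers of infinitely many conformal types.*

Thus a closed connected surface has a Willmore minimizer in $\mathbb R^3$ if and only if it is orientable or has odd Euler characteristic. The case $n=2$ disproves Kusner's conjecture. We make no claim about its restriction to the regular homotopy class of $\tau_{1,2}$, or to doubles of Möbius bands.

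Part 2 rests on the following result, which is new for $n\ge3$.

**Theorem B.** *For every odd $n$ there is a complete minimal immersion into $\mathbb R^3$ of $N_n$ minus three points, with three embedded planar ends.*

**An analogy.** Keller, Mondino and Rivière [KMR, §4.3] analyse a dichotomy in which a large piece of a surface carries a constraint, while a shrinking piece carries the topology. By cutting and filling, they find that the shrinking piece costs its own Willmore energy minus $4\pi$. In their problem this cost is positive, and they use it to exclude the dichotomy.

Our constructions resemble this dichotomy. Here the constraint is the multiple point forced by non-orientability. At a double point, the shrinking piece can be attached along two sheets. If that piece is an inverted catenoid, it costs $8\pi-2\cdot4\pi=0$. Section 2 carries this out with an arbitrarily small error, which settles even genus. Sections 3–5 carry it out with no error, at a self-tangency of a minimal projective plane, which settles odd genus.

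The second construction uses the spinor representation [KS] and opens nodes in the spirit of Traizet [Tr]. The necks are balanced at the zeros of a Hermite polynomial. This is Stieltjes' equilibrium, which was used for helicoidal surfaces in [TW].

## 2. Lower bounds and even genus

We use the standard inversion formula ([K2], [BK, §2]). If $f$ immerses a closed surface and $o\in\mathbb R^3$ has exactly $m$ preimages, then $\hat f=(f-o)/|f-o|^2$, defined away from those preimages, satisfies
$$W(f)=4\pi m+W(\hat f).\tag{1}$$
The non-orientable case follows by passing to the double cover.

Since $N_n$ does not embed in $\mathbb R^3$, we have $W_n\ge8\pi$. The number of triple points of a generic immersion is congruent to the Euler characteristic modulo 2 [Ba]. Generic immersions are $C^2$-dense, so $W_n\ge12\pi$ for odd $n$.

**Lemma 1 (cutting and filling at a double point).** *Let $f$ immerse a closed, possibly disconnected surface $\Sigma$ in $\mathbb R^3$, with $f(a)=f(b)$ and $a\ne b$. Form $\Sigma'$ by removing small discs about $a,b$ and attaching an annulus, in either of the two possible ways. For every $\eta>0$ there is an immersion of $\Sigma'$ with energy less than $W(f)+\eta$. It can be chosen to agree with $f$ outside any given neighbourhood of $\{a,b\}$.*

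*Proof.* Assume $f(a)=0$. Fix a smooth cutoff $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

*Flatten the sheets.* Each sheet is the graph of a function $u=O(|x|^2)$ over its tangent plane, $P_a$ or $P_b$. Replace $u$ by $(1-\chi(|x|/r))u$. The second derivatives stay bounded, so the energy changes by $O(r^2)$. Both sheets are now flat near $0$.

*Flatten a catenoid.* Write the catenoid as $x_3=\pm\operatorname{arcosh}\varrho$, where $\varrho=|(x_1,x_2)|$. Multiply both graph functions by $\chi(\varrho/R)$. The resulting immersed annulus has energy $O(R^{-2}\log^2R)$. After scaling, its part outside the unit ball consists of two copies of $E=\{x_3=0,\ |x|\ge1\}$.

*Turn the ends.* Given a rotation $e^K$, with $K$ skew-symmetric, and $T\geq 1$, set
$$\Phi(x)=\exp\Big(\big[1-\chi(T^{-1}\log|x|)\big]K\Big)x,\qquad x\in E.$$
This map preserves $|x|$. It is the identity near $|x|=1$ and equals $e^K$ for $|x|\ge e^{2T}$. Its differential is within $O(1/T)$ of an isometry, and $|D^2\Phi|\le C/(T|x|)$. For large $T$ it is therefore an immersion, with energy at most
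$$C\int_1^{e^{2T}}\frac{d\varrho}{T^2\varrho}=\frac{2C}{T}.$$

Apply this separately to the two ends, using rotations that take the horizontal plane to $P_a$ and to $P_b$. Shrink the resulting annulus and use it to replace two small flat discs. The total added energy is less than $\eta$ if $r$ is small and $R,T$ are large.

Finally, precomposing the second rotation with $\operatorname{diag}(1,-1,-1)\in SO(3)$ changes one attaching map by a reflection of the circle. So both ways of attaching the annulus occur. ∎

The two flattening steps are familiar; see [Wo]. The turning step exploits the failure of the embedding $W^{2,2}\subset C^1$, as do the examples in [To].

**Proof of Theorem A(1).** Let $n=2k$. Take two oriented round spheres meeting in a circle; their total energy is $8\pi$. Apply Lemma 1 at $k+1$ points of the circle. Attach the first annulus compatibly with the orientations and the second incompatibly. The result is connected and non-orientable, with Euler characteristic $2-2k$. Hence $W_n=8\pi$.

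Suppose that $f:N_n\to\mathbb R^3$ has $W(f)=8\pi$, and let $o$ be a double point. By (1), $\hat f$ is a proper minimal immersion with exactly two ends. Each end has area growth $(1+o(1))\pi R^2$ and stays at bounded distance from the corresponding tangent plane of $f$ at $o$.

If these planes agree, the coordinate of $\hat f$ normal to them is a bounded harmonic function on a punctured compact surface. It is therefore constant.

If the planes are transverse, $f$ has a curve of double points, so $\hat f$ has a double point. The density there equals the density $2$ at infinity. By the monotonicity formula $\hat f$ is a cone, and being smooth it is totally geodesic.

In both cases $\hat f$ lies in a plane. Then $f$ immerses $N_n$ in a plane or a round sphere, contradicting non-orientability. ∎

## 3. A minimal projective plane with a self-tangency

### 3.1 Spinors

A *spinor* is a meromorphic function $s(z)$, regarded as $s\sqrt{dz}$. Its order at $\infty$ is that of $zs$. The group $SL_2(\mathbb C)$ acts by
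$$\gamma^*s=\frac{s\circ\gamma}{\gamma_{21}z+\gamma_{22}},$$
so that $\gamma^*(st\,dz)=(\gamma^*s)(\gamma^*t)\,dz$. Put
$$I(z)=-1/\bar z,\qquad (Js)(z)=\overline{s(Iz)}/z .$$
The operator $J$ is antilinear, satisfies $J^2=-1$, and commutes with $SU(2)$. For each $\gamma\in SL_2(\mathbb C)$ there is $\tilde\gamma\in SL_2(\mathbb C)$, acting on the sphere as $I\gamma I$, with $\tilde\gamma^*=J\gamma^*J^{-1}$.

Given $s$, put $t=Js$ and
$$\omega(s)=\big(s^2+t^2,\ -i(s^2-t^2),\ -2ist\big)\,dz .$$
With the complex bilinear dot product,
$$\omega\cdot\omega=0,\qquad \overline{I^*\omega}=\omega.\tag{2}$$
Locally $X=\operatorname{Re}\int\omega$ is a conformal minimal immersion wherever $s,t$ are holomorphic with no common zero. Write $X=(\xi,h)\in\mathbb C\times\mathbb R$. Then
$$d\xi=s^2dz+\overline{t^2dz},\qquad dh=2\operatorname{Im}(st\,dz).\tag{3}$$
The substitutions $s\mapsto c_1s+c_2Js$, with $(c_1,c_2)\neq0$, realize all rotations and dilations of $\mathbb R^3$.

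At a double pole, write $\omega=(V\zeta^{-2}+R\zeta^{-1}+\cdots)d\zeta$ in a local coordinate $\zeta$. The limiting normal is parallel to $\operatorname{Re}V\times\operatorname{Im}V$. If $R=0$, the pole is an embedded planar end.

**Lemma 2.** *Let $\omega$ be a meromorphic form satisfying (2) on a compact Riemann surface with an antiholomorphic involution $I$. Suppose its poles are six double poles $e_i,Ie_i$, $i=1,2,3$. If the real periods around $e_1,e_2,e_3$ vanish and the three limiting normals are linearly independent, then all residues vanish.*

*Proof.* The period condition makes the residue $R_i$ at $e_i$ real. Nullity gives $V_i\cdot R_i=0$, so $R_i$ is parallel to the $i$th normal. The residue at $Ie_i$ is $\bar R_i=R_i$. The residue theorem now gives $R_1+R_2+R_3=0$, so each $R_i$ is zero. ∎

### 3.2 The base surface

We use an explicit member of Bryant's family of three-ended projective planes [Br]. Let $c=\sqrt5/3$ and $Q=z^4+2cz^2+1$, and set
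$$s_0=\frac{1+\sqrt5z^2}{zQ},\qquad t_0=Js_0=-\frac{z^2(z^2+\sqrt5)}{Q}.$$
These spinors have no common zero. Differentiation verifies that
$$s_0^2=\Big(\frac{-1}{zQ}\Big)',\quad t_0^2=\Big(\frac{z^5}{Q}\Big)',\quad s_0t_0=\Big(\frac{3(1-z^4)}{4Q}\Big)',\quad s_0t_0'-t_0s_0'=-\frac{3\sqrt5}{Q}.\tag{4}$$
Hence $\omega(s_0)=dZ$, where
$$Z=X+iY=\frac{\big(z^6-1,\ i(z^6+1),\ \tfrac{3i}2(z^5-z)\big)}{zQ},\qquad Z\circ I=\bar Z .$$
The map $Z$ has six simple poles: $0$, $\infty$ and the roots of $Q$. So $X$ is a minimal projective plane with three embedded planar ends.

**Lemma 3.** *The three limiting normals of $X$ are linearly independent. Moreover, there are points $p$ and $q\notin\{p,Ip\}$ such that:*

* *$X(p)=X(q)$, and the tangent planes there agree;*
* *the second fundamental forms at $p$ and $q$ differ;*
* *$|Y(p)|\ne|Y(q)|$.*

*Proof.* On the unit circle,
$$Z(e^{i\theta})=\frac{(i\sin3\theta,\ i\cos3\theta,\ -\tfrac32\sin2\theta)}{\cos2\theta+c}.$$
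Thus $X$ maps the circle, minus the poles, into the vertical axis, with
$$\frac{dh}{d\theta}=-\frac{3(1+c\cos2\theta)}{(\cos2\theta+c)^2}<0.$$
Define $\theta_0\in(0,\pi/2)$ by $\cos2\theta_0=-c$. Each of the arcs $(0,\theta_0)$ and $(\pi/2,\pi-\theta_0)$ is mapped diffeomorphically onto the negative vertical axis.

By (3), the radial derivative of $\xi$ on the circle is a positive multiple of $\overline{z(\sqrt5+z^2)^2}$. The tangent plane is therefore spanned by the vertical and the horizontal vector $e^{-i\psi}$, where
$$\psi(\theta)=\theta+2\arg(\sqrt5+e^{2i\theta}),\qquad \psi'=\frac{6\sqrt5\,(\cos2\theta+c)}{|\sqrt5+e^{2i\theta}|^2}.$$
We have $\psi(0)=0$, $\psi(\pi/2)=\pi/2$ and $\psi(\pi-\theta)=\pi-\psi(\theta)$. Also $\psi$ decreases on $(\theta_0,\pi/2)$, and $|\arg(\sqrt5+e^{2i\theta})|<\pi/4$. It follows that
$$\pi/2<\psi(\theta_0)<\pi.$$
So the ends at $\theta_0$ and $\pi-\theta_0$ have non-parallel vertical limiting planes. The end at $z=0$ is horizontal. This proves the independence of the normals.

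Parametrize both arcs by the depth $-h$. The value of $\psi$ on the first arc minus its value on the second has positive derivative. It runs from $-\pi/2$ to $2\psi(\theta_0)-\pi>0$, so it vanishes at some depth. Let $p,q$ be the corresponding points. The tangent planes agree there and turn at different rates along the common line. Hence the second fundamental forms differ.

Finally, $|Y|=|\cos2\theta+c|^{-1}$ on the circle. Suppose $|Y(p)|=|Y(q)|$. Then the two values of $\cos2\theta+c$ are opposite. Since the heights agree, the two values of $\sin2\theta$ are opposite too. The two values of $\cos2\theta$ thus have equal squares and sum $-2c\neq0$. Both must equal $-c$, which is impossible. ∎

**Normalization.** Rotate $\mathbb R^3$ so that the common tangent plane is horizontal. Then $s_0t_0$ vanishes at $p$ and $q$. The map $I$ exchanges the zeros of $s_0$ and $t_0$. So, after replacing $p$ or $q$ by its antipode if necessary, we have $t_0(p)=s_0(q)=0$.

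Change $z$ by an element of $SU(2)$ so that $p,q,Ip,Iq$ and the six poles are all finite. Label the poles $e_1,\dots,e_6$, with $e_{i+3}=Ie_i$ and with $e_1$ coming from a root of $Q$. We keep the names $s_0,t_0,Z$. Define $\alpha,\beta\neq0$ and $\kappa_\pm$ by
$$s_0(p)=\alpha,\qquad t_0(q)=\beta,\qquad t_0'(p)=i\kappa_+\alpha^3,\qquad s_0'(q)=i\bar\kappa_-\beta^3.\tag{5}$$
By (3), in coordinates centred at $X(p)$ the two sheets are the graphs $h=\operatorname{Re}(\kappa_\pm\xi^2)+O(|\xi|^3)$. Hence $\kappa_+\ne\kappa_-$. After a dilation and a rotation about the vertical, we may assume
$$\kappa_--\kappa_+=2.\tag{6}$$

### 3.3 Nondegeneracy

Consider the spinors
$$\sigma=\sum_{i=1}^6\frac{a_i}{z-e_i},\qquad e_{i+3}=Ie_i,$$
whose parameters $(e_1,e_2,e_3,a)\in\mathbb C^9$ are close to those of $s_0$. Fix small discs $U_p,U_q$ about $p,q$. Fix a simple path $\Gamma$ from $p$ to $q$ that is radial in these discs and avoids $Ip$, $Iq$ and the poles. Using the form $\omega(\sigma)$, define
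$$\operatorname{Per}(\sigma)=\Big(\operatorname{Re}\oint_{e_i}\omega(\sigma)\Big)_{i=1}^3\in\mathbb R^9,\qquad \operatorname{Gap}(\sigma)=\int_\Gamma dh\in\mathbb R .$$
Both vanish at $s_0$.

**Lemma 4.** *The map $(\operatorname{Per},\operatorname{Gap})$ is a submersion at $s_0$.*

*Proof. Step 1: $d\operatorname{Per}$ is onto.* With $\zeta=z-e_i$, expand
$$\sigma=a_i\zeta^{-1}+a_i^0+a_i^1\zeta+\cdots,\qquad J\sigma=b_i\zeta^{-1}+b_i^0+b_i^1\zeta+\cdots.$$
The residue $R_i$ of $\omega(\sigma)$ is an invertible linear function of
$$(a_ia_i^0,\ b_ib_i^0,\ a_ib_i^0+b_ia_i^0).$$
Since $(a_i,b_i)\ne0$, it is an injective linear function of $(a_i^0,b_i^0)$. In particular $a^0=b^0=0$ at $s_0$.

Take a variation in $\ker d\operatorname{Per}$. The vectors $\dot R_i$ are real. They satisfy $V_i\cdot\dot R_i=0$, because $R_i=0$ at $s_0$, and they satisfy $\dot R_1+\dot R_2+\dot R_3=0$. As in Lemma 2, all the $\dot R_i$ vanish, and hence $\dot a^0=0$. Thus $\ker d\operatorname{Per}\subset\ker da^0$. It suffices to show that $da^0$ has real rank at least $9$.

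We have $a^0=\Omega a$ and $b^0=\Omega b$, where $\Omega_{ij}=(e_i-e_j)^{-1}$ for $i\neq j$ and $\Omega_{ii}=0$. This matrix is skew-symmetric and contains an invertible $3\times3$ Cauchy block. So its complex rank is at least $4$. Varying $a$ gives the range of $\Omega$. This has real dimension at least $8$ and is annihilated by $b^T$, since $\Omega b=0$.

Now keep $a$ fixed and move $e_1$ with velocity $w$, so that $e_4$ has velocity $\bar w/\bar e_1^{\,2}$. Then
$$b^T\dot a^0=T_1w+T_4\bar w/\bar e_1^{\,2},\qquad T_i=b_ia_i^1-a_ib_i^1.$$
The residue of $s_0t_0'-t_0s_0'$ at $e_1$ is $-2T_1$. It is nonzero by (4); our normalizations preserve the poles of this quadratic differential. So $b^T\dot a^0\ne0$ for some $w$, which gives a ninth direction.

*Step 2: $d\operatorname{Gap}$ is nonzero on $\ker d\operatorname{Per}$.* Following Bryant [Br], we apply conformal maps of $\mathbb C^3$ to the null curve $Z$. For $w\in\mathbb R^3$ and small real $\mu$, put
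$$Z_\mu=\frac{Z-\mu(Z\cdot Z)w}{1-2\mu\,w\cdot Z+\mu^2|w|^2Z\cdot Z}.$$
Then $dZ_\mu$ is null and $Z_\mu\circ I=\bar Z_\mu$.

The residues of $Z$ are null vectors, so $Z\cdot Z$ has at most simple poles. Multiplying numerator and denominator by $\prod(z-e_i)$ turns them into polynomials of degree at most six. Thus $Z_\mu$ has six simple poles, which depend smoothly on $\mu$, and $dZ_\mu$ has no zero.

A null vector of polynomials with no common zero has the form $(A^2+B^2,-i(A^2-B^2),-2iAB)$, with polynomials $(A,B)$ unique up to a common sign. So $dZ_\mu$ comes from a smooth family of spinor pairs $(s_\mu,t_\mu)$ with at most simple poles at these six points. The reality condition gives $t_\mu=\pm Js_\mu$, and the sign is $+$ by continuity. Hence $s_\mu$ is a curve in our parameter space along which $\operatorname{Per}=0$.

Let $\nu$ be the vertical unit vector. At $\mu=0$ we have $\dot Z=2(w\cdot Z)Z-(Z\cdot Z)w$, so
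$$\nu\cdot\operatorname{Re}\dot Z=w\cdot\big(2(\nu\cdot X)X-|X|^2\nu\big)+w\cdot\big(|Y|^2\nu-2(\nu\cdot Y)Y\big).$$
The first term is the same at $p$ and $q$. The vector in the second bracket has length $|Y|^2$, so it differs at $p$ and $q$ by Lemma 3. Hence $\frac{d}{d\mu}\operatorname{Gap}(s_\mu)\neq0$ at $\mu=0$ for a suitable $w$. ∎

## 4. Inserting $k$ necks

### 4.1 The limiting equations

Fix $k\ge1$. Let $x^0_1,\dots,x^0_k$ be the zeros of the Hermite polynomial $H_k$; they are real and simple. The equation $H_k''-2xH_k'+2kH_k=0$ gives
$$x_j^0=\sum_{m\ne j}\frac1{x_j^0-x_m^0}.$$
For $\lambda=(v,x,y,\tau)\in\mathbb R^9\times(\mathbb C^k)^3$ near $\lambda^0=(0,x^0,x^0,\mathbf 1)$, define
$$F_j=\bar\tau_j\Big(\kappa_-y_j-\sum_{m\ne j}\frac{\bar\tau_m}{y_j-y_m}\Big)-\tau_j\Big(\kappa_+x_j+\sum_{m\ne j}\frac{\tau_m}{x_j-x_m}\Big),$$
$$G_0(\lambda)=\Big(v,\ \ \operatorname{Im}\tau_j,\ \ \operatorname{Re}\big(\tau_j+\textstyle\sum_m\tau_m\big)-k-1,\ \ y_j-x_j,\ \ F_j\Big)_{j=1}^k .$$
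The domain and target both have real dimension $9+6k$.

**Lemma 5.** *The point $\lambda^0$ is a nondegenerate zero of $G_0$.*

*Proof.* The first four groups of equations are affine, and they are equivalent to $v=0$, $\tau=\mathbf 1$, $y=x$. Under these conditions (6) gives
$$F_j=2\Big(x_j-\sum_{m\ne j}\frac1{x_j-x_m}\Big).$$
This vanishes at $x^0$. Its complex Jacobian there is the matrix of the positive definite form
$$2\sum_j|w_j|^2+2\sum_{j<m}\frac{|w_j-w_m|^2}{(x^0_j-x^0_m)^2}.\qquad∎$$

Fix a closed ball $\mathcal B$ about $\lambda^0$ containing no other zero of $G_0$. Take it so small that throughout $\mathcal B$ the numbers $\operatorname{Re}x_j$ are distinct, the numbers $\operatorname{Re}y_j$ are distinct, and $|\tau_j-1|\le\frac12$.

From now on $\delta>0$ is small and $L=\log(1/\delta)$. All estimates are uniform for $\lambda\in\mathcal B$.

### 4.2 The Riemann surface

Using a smooth local right inverse from Lemma 4, choose $\sigma=s_0+O(\delta^2L)$, in the sense of its parameters, with
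$$\operatorname{Per}(\sigma)=\delta^2L\,v,\qquad \operatorname{Gap}(\sigma)=-4(k+1)\delta^2L.\tag{7}$$
Put
$$p_j=p+\frac{\delta x_j}{\alpha^2},\qquad q_j=q+\frac{\delta\bar y_j}{\beta^2},\qquad \varepsilon_j=\frac{i\delta^2\tau_j}{\alpha\beta},\qquad \gamma_j(z)=q_j-\frac{\varepsilon_j^2}{z-p_j}.$$
Lift $\gamma_j$ to $SL_2(\mathbb C)$ so that
$$\gamma_j^*f=\frac{\varepsilon_j}{z-p_j}\,f\circ\gamma_j,\qquad (\gamma_j^{-1})^*f=\frac{-\varepsilon_j}{z-q_j}\,f\circ\gamma_j^{-1}.\tag{8}$$

Let $\mathcal A=\{\gamma_j^{\pm1},\tilde\gamma_j^{\pm1}:1\le j\le k\}$. To each $g\in\mathcal A$ we attach a point $z_g$ and two discs $\Delta_g\subset D_g$:

* For $g=\gamma_j$ take $z_g=p_j$, and for $g=\gamma_j^{-1}$ take $z_g=q_j$. The discs are centred at $z_g$, with radii $|\varepsilon_j|$ and $\rho\delta$.
* For $g=\tilde\gamma_j^{\pm1}$, take the images of these points and discs under $I$.

The constant $\rho>0$ is fixed so small that the discs $D_g$ remain disjoint when their radii are doubled.

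Each $g$ maps the exterior of $\Delta_g$ onto $\Delta_{g^{-1}}$. Remove all the discs $\Delta_g$ from the sphere, and identify $\partial\Delta_g$ with $\partial\Delta_{g^{-1}}$ by $g$. This gives a compact Riemann surface $M$ of genus $2k$. The map $I$ descends to an antiholomorphic involution of $M$ without fixed points, and $M/I\cong N_{2k+1}$.

### 4.3 The spinor

Suppose $f$ is holomorphic and bounded on $D_{g^{-1}}$. By (8) and its conjugate under $J$, the spinor $g^*f$ is holomorphic outside a disc of radius $O(\delta^3)$ about $z_g$, and
$$|g^*f(z)|\le\frac{C\delta^2}{|z-z_g|}\,\sup_{D_{g^{-1}}}|f|\qquad(z\notin\Delta_g).\tag{9}$$
We seek functions $u_g$, bounded and holomorphic outside $\bar D_g$ and vanishing at $\infty$, such that
$$u_g=g^*r_{g^{-1}},\qquad\text{where}\quad r_g=\sigma+\sum_{g'\ne g}u_{g'}.\tag{10}$$
By (9), the linear part of this fixed point problem has norm $O(\delta)$ in the supremum norm. So it has a unique solution, of size $O(\delta)$. The solution is a uniformly convergent Neumann series, and hence depends continuously on $\lambda$. Equation (10) extends each $u_g$ holomorphically across $\partial\Delta_g$.

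Set
$$s=\sigma+\sum_gu_g,\qquad t=Js.$$
Near $\partial\Delta_g$ we have
$$g^*s=g^*r_{g^{-1}}+g^*u_{g^{-1}}=u_g+r_g=s.$$
By uniqueness, $t$ is obtained from $J\sigma$ by the same construction, so $g^*t=t$ as well. Therefore $\omega(s)$ descends to a meromorphic form on $M$ satisfying (2).

For $f\in\{s,t\}$, let $f_0$ be the corresponding one of $s_0,t_0$. Let $f_j^+$ and $f_j^-$ be the regular parts $r_{\gamma_j}$ and $r_{\gamma_j^{-1}}$ of $f$. On the doubled discs about $p_j$ and $q_j$,
$$f_j^+=f_0(p)+O(\delta),\qquad f_j^-=f_0(q)+O(\delta).\tag{11}$$
Substitute (11) into (8) and (10). In $U_p$, outside the removed discs, we get
$$s=\sigma+O(E),\qquad t=J\sigma+\sum_m\frac{\varepsilon_m\beta}{z-p_m}+O(E),\qquad E=\delta^2+\sum_m\frac{\delta^3}{|z-p_m|}.\tag{12}$$
In $U_q$, with $q_m$ replacing $p_m$ in $E$, we get
$$t=J\sigma+O(E),\qquad s=\sigma-\sum_m\frac{\varepsilon_m\alpha}{z-q_m}+O(E).\tag{13}$$
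The same formulas hold for $f_j^\pm$ on their discs, with the terms $m=j$ omitted from all sums. Away from fixed neighbourhoods of $p,q,Ip,Iq$, the spinors $s-\sigma$ and $t-J\sigma$ are holomorphic and $O(\delta^2)$.

In particular, **$s$ and $t$ have no common zero**. Indeed $E=O(\delta)$ outside the removed discs, so $s\ne0$ near $p$ and $t\ne0$ near $q$. Applying $J$ handles $Ip$ and $Iq$. Elsewhere $(s,t)$ is a small perturbation of $(s_0,t_0)$.

The only poles of $\omega(s)$ on $M$ are double poles at the six poles $e_i$ of $(\sigma,J\sigma)$. The three limiting normals are close to those in Lemma 3, so they are linearly independent.

## 5. Closing the periods

In this section $d\xi$ and $dh$ are the forms (3) for $s$.

### 5.1 The ends

By (7), for $i=1,2,3$,
$$\operatorname{Re}\oint_{e_i}\omega(s)=\delta^2L\,v_i+O(\delta^2),\tag{14}$$
where $v=(v_1,v_2,v_3)\in(\mathbb R^3)^3$.

### 5.2 Around the necks

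Let $A_j=\partial D_{\gamma_j}$. On this circle, $f=f_j^++\gamma_j^*f_j^-$ for $f\in\{s,t\}$.

The product of two regular parts has zero integral over $A_j$. So does the product of two terms $\gamma_j^*f_j^-$, since it is holomorphic outside $A_j$ and is $O(z^{-2})$ at infinity. On $A_j$ we have $\gamma_j(z)=q_j+O(\delta^3)$, and (11) with Cauchy's estimate bounds $(f_j^-)'$. Hence, for $f,\hat f\in\{s,t\}$,
$$\frac1{2\pi i}\oint_{A_j}f\hat f\,dz=\varepsilon_j\big(f_j^+(p_j)\hat f_j^-(q_j)+f_j^-(q_j)\hat f_j^+(p_j)\big)+O(\delta^5).$$

By (5) and (11)–(13),
$$s_j^+(p_j)=\alpha+O(\delta),\qquad t_j^+(p_j)=i\delta\alpha\Big(\kappa_+x_j+\sum_{m\ne j}\frac{\tau_m}{x_j-x_m}\Big)+O(\delta^2L),$$
$$t_j^-(q_j)=\beta+O(\delta),\qquad s_j^-(q_j)=i\delta\beta\Big(\bar\kappa_-\bar y_j-\sum_{m\ne j}\frac{\tau_m}{\bar y_j-\bar y_m}\Big)+O(\delta^2L).$$
Since $\varepsilon_j\alpha\beta=i\delta^2\tau_j$, formula (3) gives
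$$\oint_{A_j}dh=-4\pi\delta^2\operatorname{Im}\tau_j+O(\delta^3),\qquad \overline{\oint_{A_j}d\xi}=4\pi i\,\delta^3F_j+O(\delta^4L).\tag{15}$$

### 5.3 Through the necks

Define a closed curve $B_j$ on $M$, depending continuously on $\lambda$, as follows.

1. Start on $\partial\Delta_{\gamma_j}$ and follow the ray from $p_j$ in direction $i/\alpha^2$ out to $\partial U_p$.
2. Continue along $\partial U_p$, then along $\Gamma$, then along $\partial U_q$.
3. Come in to $\partial\Delta_{\gamma_j^{-1}}$ along the ray from $q_j$ in direction $-i/\beta^2$.
4. Follow the shorter arc of that circle to the point identified with the starting point. This arc subtends the angle $2|\arg\tau_j|\le\pi/3$.

First integrate $\omega(\sigma)$ along this path in the plane. By Cauchy's theorem, the path can be replaced by $\Gamma$ together with two segments of length $O(\delta)$. The horizontal integral over $\Gamma$ is $O(\delta^2L)$, because it vanishes for $s_0$. On the two segments $\sigma J\sigma=O(\delta)$. So the horizontal and vertical contributions of $\omega(\sigma)$ are
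$$\delta(y_j-x_j)+O(\delta^2L)\qquad\text{and}\qquad \operatorname{Gap}(\sigma)+O(\delta^2).$$

Next integrate $\omega(s)-\omega(\sigma)$. Part 2 contributes $O(\delta^2)$. So does part 4, where the integrand is bounded and the length is $O(\delta^2)$.

On part 1, put $r=|z-p_j|$. The numbers $\operatorname{Re}x_m$ are distinct, so $|z-p_m|\ge C^{-1}(r+\delta)$ for $m\ne j$. Therefore
$$E=O(\delta^2+\delta^3/r),\qquad \int E\,dr=O(\delta^2).$$
Also $\sigma=\alpha+O(r+\delta)$, and $s,t$ are bounded. Now (12) gives
$$s^2-\sigma^2=O(E),\qquad t^2-(J\sigma)^2=O(\delta^2/r),$$
$$st-\sigma J\sigma=i\delta^2\sum_m\frac{\tau_m}{z-p_m}+O(E).$$
The integral of $dz/(z-p_m)$ along the ray is $2L+O(1)$ if $m=j$, and $L+O(1)$ otherwise. Thus part 1 contributes $O(\delta^2L)$ horizontally, and vertically it contributes
$$2\delta^2L\operatorname{Re}\Big(\tau_j+\sum_m\tau_m\Big)+O(\delta^2).$$
Part 3 gives the same estimates, because both the sign in (13) and the direction of travel are reversed. Adding the contributions and using (7), we obtain
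$$\begin{aligned}\int_{B_j}d\xi&=\delta(y_j-x_j)+O(\delta^2L),\\ \int_{B_j}dh&=4\delta^2L\Big(\operatorname{Re}\big(\tau_j+\textstyle\sum_m\tau_m\big)-k-1\Big)+O(\delta^2).\end{aligned}\tag{16}$$

### 5.4 Proof of Theorem B

The case $n=1$ is the surface of §3.2, so let $n=2k+1$ with $k\ge1$.

Divide the left sides of (14), (15) and (16) by their respective leading factors
$$\delta^2L,\qquad -4\pi\delta^2,\qquad 4\pi i\delta^3,\qquad \delta,\qquad 4\delta^2L.$$
After reordering components, this defines continuous maps $G_\delta:\mathcal B\to\mathbb R^{9+6k}$ that converge uniformly to $G_0$ as $\delta\to0$. By Lemma 5 and the choice of $\mathcal B$, the Brouwer degree $\deg(G_0,\mathcal B,0)$ is $\pm1$. So $G_\delta$ has a zero for every sufficiently small $\delta$.

At such a zero, $\operatorname{Re}\omega(s)$ has zero period on the curves $A_j$, $B_j$ and on the loops around $e_1,e_2,e_3$. By (2), the same holds on their images under $I$. These curves generate the first homology of $M\setminus\{e_1,\dots,e_6\}$. Hence
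$$X_\delta=\operatorname{Re}\int\omega(s)$$
is single-valued. It is a minimal immersion, since $s$ and $t$ have no common zero.

By (2), the difference $X_\delta\circ I-X_\delta$ is constant, and the constant is zero because $I^2=\mathrm{id}$. So $X_\delta$ descends to $N_{2k+1}$ minus three points. By Lemma 2 all residues vanish. The three ends are therefore complete, embedded and planar. ∎

### 5.5 Proof of Theorem A(2)

Let $X$ be a surface from Theorem B, translated so that it misses the origin. Put $f=X/|X|^2$.

At an end, $X=\operatorname{Re}(V/\zeta)+S(\zeta)$, where $S$ is smooth, $V\ne0$ and $V\cdot V=0$. Since $|\operatorname{Re}(V/\zeta)|^2=|V|^2/(2|\zeta|^2)$, we have
$$f=\frac{\operatorname{Re}(V\bar\zeta)+|\zeta|^2S}{\tfrac12|V|^2+2\operatorname{Re}(V\bar\zeta)\cdot S+|\zeta|^2|S|^2}.$$
This is a smooth immersion at $\zeta=0$. So $f$ is a smooth immersion of $N_n$, and the origin has exactly three preimages. By (1), $W(f)=12\pi$, which equals the lower bound of Section 2.

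Finally, let $k\ge1$. The annulus $D_{\gamma_1}\setminus\bar\Delta_{\gamma_1}$ is non-separating in $M$, and its modulus tends to infinity as $\delta\to0$. On a fixed compact Riemann surface, the moduli of essential annuli are bounded. Hence the minimizers realize infinitely many conformal types. ∎
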